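\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\St}{\mathbb S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\W}[5]{W\!\left(\begin{matrix}#1&#2\\#3&#4\end{matrix}\,\middle|\,#5\right)}

\title{The Fusion RSOS Model in Regime IV\\ and\\ the Massless Flow between Coset Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the largest transfer matrix eigenvalue of the $k$-fusion RSOS model in regime IV follows the massless renormalization group flow conjectured by Al.~Zamolodchikov. For all $l>k\ge1$, its finite-size correction converges to the solution of his thermodynamic Bethe ansatz equations. The effective central charge decreases strictly from that of $SU(2)_k\times SU(2)_l/SU(2)_{k+l}$ to that of $SU(2)_k\times SU(2)_{l-k}/SU(2)_{l}$. The case $k=1$ connects any two consecutive unitary minimal models. On a second, longer scale the central charge falls to zero, and we determine this crossover too. We also prove that, apart from bulk terms, the massless and massive scaling functions are one convergent power series taken at opposite values of the coupling. The proofs use no hypothesis on Bethe roots or on the zeros of eigenvalues.
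\end{abstract}

\section{Introduction}

The fusion RSOS models of Date, Jimbo, Kuniba, Miwa and Okado \cite{DJKMO} are solvable lattice models with elliptic Boltzmann weights. Such a model is specified by two positive integers $k,l$. Its heights lie in $\{1,\dots,r-1\}$ with $r=k+l+2$, and $k$ is the degree of fusion. For $k=1$ it is the model of Andrews, Baxter and Forrester \cite{ABF}. The nome $t\in(-1,1)$ of the weights measures the distance from criticality. At $t=0$ one expects the coset theory $SU(2)_k\times SU(2)_l/SU(2)_{k+l}$, of central charge
\begin{equation}
c_{k,l}=\frac{3k}{k+2}+\frac{3l}{l+2}-\frac{3(k+l)}{k+l+2}.
\end{equation}
For $t>0$ (regime III), Konno \cite{Konno} used the elliptic algebra $U_{q,p}(\widehat{sl_2})$ to describe the model as a $q$-deformation of this coset. Behind that description is the belief that the elliptic model is an exact lattice version of the coset theory perturbed by its field of weight $1-2/r$.

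This belief has its strongest consequence for $t<0$ (regime IV). With this sign of the coupling and $l>k$, the perturbed theory should stay massless and flow to the coset with levels $(k,l-k)$. The flow was found by perturbation theory at large $l$ \cite{Z87,LC,CSS}. For arbitrary $k<l$, Al.~Zamolodchikov \cite{Z91} made two predictions.
\begin{enumerate}
\item On a circle of scaled length $R$, the ground state energy is given by an explicit system of thermodynamic Bethe ansatz (TBA) equations. The resulting effective central charge $C^-_{k,l}(R)$ runs from $c_{k,l}$ to $c_{k,l-k}$.
\item Up to bulk terms, $C^-_{k,l}$ is the analytic continuation of the massive scaling function $C^+_{k,l}$ to the opposite sign of the coupling (see also \cite{RST}).
\end{enumerate}

The closest earlier work is that of Pearce and Nienhuis \cite{PN}. They obtained these TBA equations from the functional relations \cite{BR,KP} of the lattice model. Their derivation assumes that the largest eigenvalue has no zeros in certain strips and that the scaling limit exists. Excited states were treated in the same spirit for $r=5$ in \cite{PCA}. Rigorous results are available for the six-vertex model, on its leading eigenvalues \cite{Koz,DKKMT} and its Gaussian scaling limit \cite{DKLM}, and for the thermodynamics of the XXZ chain \cite{String}. We know of no published proof of either prediction, even for the flow from the tricritical Ising model to the Ising model.

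Here we prove both, taking the lattice model as the definition of the perturbed theory. Let $\Lambda_N$ be the largest eigenvalue of the isotropic transfer matrix of width $N\in4\Z$, and write
\begin{equation}\label{defc}
\log\Lambda_N(t)=N\log\kappa(t)+\frac{\pi}{6N}\,c_N(t),\qquad \kappa=\lim_{N\to\infty}\Lambda_N^{1/N}.
\end{equation}
Our main result (Theorem \ref{main}) is that, for $k<l$ and uniformly in $-1<t\le0$,
\begin{equation}
c_N(t)=C^-_{k,l}\bigl(4N|t|^{r/4}\bigr)+C^+_{k,l-k}\bigl(4N|t|^{r/2}\bigr)-c_{k,l-k}+o(1).
\end{equation}
Thus for small $t<0$ the model displays the three central charges $c_{k,l}$, $c_{k,l-k}$ and $0$ in turn as the width grows. The second crossover accounts for the doubling of the correlation length exponent in regime IV, which was observed in \cite{BP,PN} and discussed in \cite{Huse}. The second prediction is Theorem \ref{sign}.

The proofs start from one remark. {\it A zero of an eigenvalue can enter the analyticity strip only through its boundary, and the functional relations exclude this as long as the eigenvalues are positive on the middle line.} We exploit it in two stages.
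\begin{enumerate}
\item We stagger the columns, as in the quantum transfer matrix method \cite{Kl}, until neighbouring columns form singlets. There one eigenvalue is explicit. We follow it back to the homogeneous model, and it remains positive and free of zeros.
\item Every other eigenvalue gives a subsolution of the integral equations solved by this one. A comparison principle then shows that we have followed the largest eigenvalue.
\end{enumerate}
Neither stage requires the fused weights to be positive.

Section 2 defines the scaling functions and establishes their properties. Section 3 sets up the model and finds the singlet eigenvalue. Section 4 determines the largest eigenvalue at finite width. Section 5 contains the two main theorems, and Section 6 says what is left open. A dilogarithm computation is deferred to the Appendix.

\section{Scaling Functions of the Perturbed Coset Theory}

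\subsection{The TBA equations}

Put $h=k+l=r-2$ and
\[
K(x)=\frac1{2\pi\cosh x},\qquad d_j=d_j^{(h)}=\frac{\sin\frac{(j+1)\pi}{h+2}}{\sin\frac{\pi}{h+2}} .
\]
Then $\int K=\frac12$, $d_0=d_h=1$ and $d_j^2=1+d_{j-1}d_{j+1}$. A {\it source} is a family $s=(s_1,\dots,s_{h-1})$ of measurable functions $\R\to[0,1]$. Its TBA equations are
\begin{equation}\label{tba}
a_j=K*\log(1+Y_j),\qquad Y_j=s_j\,e^{a_{j-1}+a_{j+1}}\qquad(1\le j\le h-1),
\end{equation}
with $a_0=a_h=0$. We write them as $a=\cA_s(a)$. Let $\mathcal U$ be the set of families of bounded measurable functions with $|\im a_j|\le\pi/4$, and put
\[
\|a\|=\max_j\ \sup_x|a_j(x)|/w_j,\qquad w_j=\sin(\pi j/h).
\]
Contraction arguments for TBA equations go back to \cite{FKS,HR}. We need the following version.

\begin{lem}\label{fix}
{\rm(i)} $\cA_s$ is a contraction of $\mathcal U$ with constant $\cos(\pi/h)$. Its fixed point $a[s]$ is real, and $0\le a_j[s]\le\log d_j$.

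{\rm(ii)} If $b$ is real and bounded and $b\le\cA_s(b)$, then $b\le a[s]$. In particular, $a[s]$ is nondecreasing in $s$.

{\rm(iii)} If $s^{(n)}\to s$ pointwise, then $a[s^{(n)}]\to a[s]$ pointwise.
\end{lem}

\begin{proof}
On the convex set $\mathcal U$ we have $\re Y_j\ge0$. Hence $|\arg(1+Y_j)|\le\pi/2$, so $\cA_s$ preserves $\mathcal U$. Also $|Y_j/(1+Y_j)|\le1$, so
\[
|\cA_s(a)_j-\cA_s(a')_j|\le\tfrac12(w_{j-1}+w_{j+1})\|a-a'\|=\cos(\pi/h)\,w_j\|a-a'\|.
\]
On real families $\cA_s(a)$ is nondecreasing in $a$ and in $s$, and it preserves the set $0\le a_j\le\log d_j$. This gives (i), and iteration gives (ii). Finally, $\cA_s^m(0)\to a[s]$ uniformly in $s$, and each iterate has property (iii) by dominated convergence.
\end{proof}

\subsection{The massive and massless flows}

\begin{dfn}\label{defC}
Put $k_+=k$ and $k_-=l$. For $0\le R\le\infty$ take the source
\begin{equation}
s_j(y)=\exp\Bigl(-\delta_{j,k}\,e^{-y}-\delta_{j,k_\pm}\tfrac{R^2}{4}\,e^{y}\Bigr),
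\end{equation}
where $R=\infty$ means $s_{k_\pm}=0$. With $Y_j$ the corresponding solution of \eqref{tba}, set
\begin{equation}
C^\pm_{k,l}(R)=\frac6{\pi^2}\int_\R e^{-y}\log(1+Y_k(y))\,dy .
\end{equation}
\end{dfn}

\noindent{\it Remark 2.1.} In the rapidity $\theta=y+\log(R/2)$, the driving term of $C^+$ is $R\cosh\theta$ on the node $k$. Those of $C^-$ are $\frac R2e^{-\theta}$ on the node $k$ and $\frac R2e^{\theta}$ on the node $l$. These are the systems of \cite{Z91}.

\begin{prop}\label{mono}
The functions $C^\pm_{k,l}$ are continuous and strictly decreasing on $[0,\infty]$, and
\[
C^\pm_{k,l}(0)=c_{k,l},\qquad C^+_{k,l}(\infty)=0,\qquad C^-_{k,l}(\infty)=c_{k,l-k}\quad(k<l).
\]
\end{prop}

\begin{proof}
We have $Y_k\le d_{k-1}d_{k+1}\exp(-e^{-y})$, so continuity follows from Lemma \ref{fix}(iii). By Lemma \ref{fix}(ii), all $a_j$ and $Y_j$ are nonincreasing in $R$. For finite $R$ all $s_j$ are positive, and $Y_{k_\pm}$ decreases strictly at every point. By \eqref{tba}, strict decrease passes from $Y_j$ to $a_j$ and then to $Y_{j\pm1}$. Hence it reaches $Y_k$.

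The value at $R=0$ is computed in the Appendix. At $R=\infty$ the massive system has $Y_k=0$. The massless system has $a_l=0$, so $a_1,\dots,a_{l-1}$ solve the system with levels $(k,l-k)$ and $R=0$.
\end{proof}

\section{The Fusion RSOS Model}

From now on $k\le l$. For a function $f(v)$ we write $f^\pm(v)=f(v\pm\frac12)$.

\subsection{Weights and functional relations}

For $-1<t<1$ put
\[
[u]=\sin\frac{\pi u}r\prod_{m\ge1}\Bigl(1-2t^m\cos\frac{2\pi u}r+t^{2m}\Bigr).
\]
If $t=e^{2\pi i\tau}\neq0$, this is a theta function with zero set $\Gamma=r\Z+r\tau\Z$. We take $\re\tau=0$ for $t>0$ and $\re\tau=\frac12$ for $t<0$. The nonzero elementary weights \cite{ABF} are
\begin{gather*}
\W{a\pm1}{a}{a}{a\mp1}{u}=[1-u],\qquad \W{a}{a\pm1}{a\pm1}{a}{u}=\frac{[1][a\pm u]}{[a]},\\
\W{a}{a\pm1}{a\mp1}{a}{u}=\frac{\sqrt{[a-1][a+1]}}{[a]}\,[u].
\end{gather*}

Let $L$ be even. Consider the span of the closed paths $(a_0,\dots,a_L=a_0)$ in $\{1,\dots,r-1\}$ with steps $\pm1$. The face operator $X_i(u)$ changes $a_i$ to $b$ with amplitude $W\bigl(\begin{smallmatrix}a_{i-1}&b\\a_i&a_{i+1}\end{smallmatrix}\big|u\bigr)$. These operators satisfy the Yang--Baxter equation and $X_i(u)X_i(-u)=[1+u][1-u]$. The amplitude of $X_i(1)$ is $[1]\,\delta_{a_{i-1},a_{i+1}}\sqrt{[a_i][b]}/[a_{i-1}]$. Crossing symmetry turns the inversion relation into
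\begin{equation}\label{cup}
\sum_g\sqrt{\frac{[g]}{[a]}}\ \W{a'}{g'}{a}{g}{u+1}\W{g'}{b'}{g}{a}{u}=[1+u][1-u]\,\delta_{a',b'}\sqrt{\frac{[g']}{[a']}} .
\end{equation}

For $\xi_1,\dots,\xi_L\in\mathbb C$ define
\[
\cT_1(v)|a\rangle=\sum_b\prod_{i=1}^L\W{b_{i-1}}{b_i}{a_{i-1}}{a_i}{v+\tfrac12-\xi_i}|b\rangle,\qquad \phi(v)=\prod_{i=1}^L[v-\xi_i].
\]
By the Yang--Baxter equation,
\begin{equation}\label{exch}
X_i(\xi_i-\xi_{i+1})\,\cT_1(v)=\cT_1(v)\big|_{\xi_i\leftrightarrow\xi_{i+1}}\,X_i(\xi_i-\xi_{i+1}).
\end{equation}
We quote the fusion hierarchy from \cite{BR,KP}. See \cite[\S1.2]{PN} for the present weights and \cite[\S3]{KNS} for inhomogeneous rows.

\begin{prop}\label{hier}
The fused transfer matrices $\cT_j(v)$ commute for all $j$ and $v$. They are entire in $v$ and $\xi$ and analytic in $t$. One has $\cT_{-1}=\cT_{h+1}=0$ and $\cT_0=\phi$, and for $0\le j\le h$
\begin{gather}
\cT_j(v)\cT_1(v\pm\tfrac{j+1}2)=\phi(v\pm\tfrac j2)\cT_{j+1}(v\pm\tfrac12)+\phi(v\pm\tfrac{j+2}2)\cT_{j-1}(v\mp\tfrac12),\label{rec}\\
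\cT_j^+\cT_j^-=\phi(v+\tfrac{j+1}2)\,\phi(v-\tfrac{j+1}2)+\cT_{j-1}\cT_{j+1}.\label{tsys}
\end{gather}
\end{prop}

We shall use two standard consequences.

\begin{lem}\label{sym}
For $t\ne0$, $\cT_j/\phi$ is $\Gamma$-periodic. For all $t$ there is a matrix $\cY$, independent of $v$, with $\cY^2=1$ and $\cT_{h-j}(v)=\cY\,\cT_j(v+\frac r2)$.
\end{lem}

\begin{proof}
Each entry of $\cT_1$ is a constant times $\prod_i[v-\xi_i+c_i]$, where $c_i=\frac14(a_{i-1}^2+b_i^2-a_i^2-b_{i-1}^2)$. Since $\sum c_i=0$, the first claim holds for $j=1$. It follows for all $j$ from \eqref{rec}.

Put $\cY(v)=\cT_h(v)/\phi(v+\frac r2)$. Equation \eqref{tsys} for $j=h$ says $\cY(v)\cY(v+1)=1$, so $\cY$ has period $2$. For generic $\xi$, the set of its possible poles is disjoint from its own translate by $2$. Hence $\cY$ is elliptic and entire, so it is constant. By continuity this holds for all $\xi$ and $t$.

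The last formula is now true for $j=-1,0$. Relation \eqref{rec} with upper signs for $\cT_{h-j}(v-\frac r2)$ is the same as \eqref{rec} with lower signs for $\cT_j(v)$. Induction on $j$ finishes the proof.
\end{proof}

\subsection{Fusion of the columns}

Let $N\in4\Z_{>0}$ and $L=kN$. Divide the columns into $N$ blocks, with
\[
\xi_{(\alpha-1)k+i}=\zeta_\alpha+\tfrac{k+1}2-i\qquad(1\le\alpha\le N,\ 1\le i\le k).
\]
By \eqref{exch} and \eqref{rec}, the space $\cH=\bigcap_{k\nmid i}\ker X_i(1)$ is invariant under all $\cT_j$. This is the fusion procedure of \cite{DJKMO} (see also \cite[\S1.1]{PN}). The space $\cH$ has a basis, analytic in $t$, labelled by the admissible rows of the $k$-fusion model. On $\cH$, the matrix $\cT_j$ is the row transfer matrix of the $k\times j$ fused weights.

\begin{dfn}
$\Lambda_N(t)$ is the spectral radius of $\cT_k(0)|_\cH$ at $\zeta_1=\dots=\zeta_N=0$. This is the transfer matrix of the homogeneous $k$-fusion model at its isotropic point.
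\end{dfn}

Put $\psi(v)=\prod_\alpha[v-\zeta_\alpha]$ and $\varphi_m(v)=\prod_{i=1}^m\psi(v+\frac{m+1}2-i)$, with $\varphi_m=1$ for $m\le0$. Thus $\phi=\varphi_k$. Define
\begin{gather*}
D_j(v)=\varphi_{k-j}(v)\,\varphi_{j-l}(v+\tfrac r2),\qquad T_j=\cT_j|_\cH/D_j,\\
I_j=\Bigl\{\tfrac{|j-k|}2+1,\ \tfrac{|j-k|}2+2,\ \dots,\ \min\bigl(\tfrac{j+k}2,\,h-\tfrac{j+k}2\bigr)\Bigr\}.
\end{gather*}
Note that $I_0=I_h=\emptyset$, $I_j\subset[1,\frac r2-1]$ and $I_{h-j}=\frac r2-I_j$. Also $T_k=\cT_k|_\cH$.

\begin{lem}\label{red}
The matrices $T_j$ are entire in $v$ and $\zeta$. They satisfy $T_0=1$, $T_{h-j}(v)=\cY\,T_j(v+\frac r2)$ and
\begin{equation}\label{Tred}
T_j^+T_j^-=F_j+G_j\,T_{j-1}T_{j+1}\qquad(1\le j\le h-1),
\end{equation}
where
\[
F_j=\prod_{b\in I_j}\psi(v+b)\psi(v-b),\qquad G_j=\psi(v)^{\delta_{j,k}}\,\psi(v+\tfrac r2)^{\delta_{j,l}} .
\]
Moreover
\begin{equation}\label{FG}
F_j^+F_j^-=G_j^+G_j^-\,F_{j-1}F_{j+1}.
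\end{equation}
\end{lem}

\begin{proof}
Let the columns $i,i+1$ lie in one block, and let $v=\xi_i-\frac12$. Their spectral parameters are $0$ and $1$. The product of their weights then depends on $a_i$ only through $\delta_{a_{i-1},a_{i+1}}\sqrt{[a_i]}$, so $\cT_1(v)$ annihilates $\ker X_i(1)$. Modulo periods, these values of $v$ are the zeros of $\varphi_{k-1}$, which are simple for generic $\zeta$. Hence $T_1$ is entire.

For $1\le j<k$, relation \eqref{rec} becomes
\[
T_{j+1}(v+\tfrac12)=T_j(v)T_1(v+\tfrac{j+1}2)-\psi(v+\tfrac{j+k+1}2)\psi(v+\tfrac{j-k-1}2)T_{j-1}(v-\tfrac12).
\]
So $T_j$ is entire for $j\le k$. For $k\le j\le l$ we have $D_j=1$. The symmetry follows from Lemma \ref{sym} and $D_{h-j}(v)=D_j(v+\frac r2)$, and it covers $j>l$.

Cancelling factors of $\psi$ gives
\[
G_j=\frac{D_{j-1}D_{j+1}}{D_j^+D_j^-},\qquad F_j=\frac{\phi(v+\frac{j+1}2)\phi(v-\frac{j+1}2)}{D_j^+D_j^-}.
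\]
These expressions turn \eqref{tsys} into \eqref{Tred}, and they imply \eqref{FG}.
\end{proof}

\subsection{The singlet point}

We now stagger the blocks:
\[
\zeta_\alpha=(-1)^\alpha\eta,\quad 0\le\eta\le\tfrac12,\qquad\text{so that}\quad\psi(v)=\bigl([v+\eta][v-\eta]\bigr)^{N/2}.
\]
A {\it joint eigenvalue} is the family of functions $(T_j(v))_{0\le j\le h}$ attached to a common eigenvector. We denote matrices and eigenvalues by the same letters. Put
\[
E_j(v)=\prod_{b\in I_j}\bigl([v+b][v-b]\bigr)^{N/2}.
\]

\begin{prop}\label{singlet}
For $\eta=\frac12$ there is a joint eigenvalue $T_j=d_jE_j$.
\end{prop}

\begin{proof}
First reverse the order of the $\xi$'s in every even block, and group each odd block with the next one. In such a pair, the $i$-th parameter from the right exceeds the $i$-th from the left by $1$.

Let $\Psi_a$ be the sum of the paths which have the form $(c_0,\dots,c_{k-1},c_k,c_{k-1},\dots,c_0)$ with $c_0=a$ on every pair. Each pair contributes a factor $\sqrt{[c_k]/[a]}$ to the coefficient. Put $\Psi_0=\Psi_r=0$. Applying \eqref{cup} from the middle of each pair outwards, we get
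\[
\cT_1(v)\Psi_a=\Xi(v+1)\,\Xi(v-1)\,(\Psi_{a-1}+\Psi_{a+1}),\qquad \Xi(v)=\prod_{i=1}^k[v+\tfrac{k+1}2-i]^{N/2}.
\]
So $\Psi=\sum_a\sin(\pi a/r)\Psi_a$ has eigenvalue $d_1\Xi(v+1)\Xi(v-1)$.

By \eqref{exch}, the original order is restored by a product $\Pi$ of operators $X_i(-m)$, with $1\le m<k$ and $i$ inside the even blocks. For any such $i$, the Yang--Baxter equation lets us write $\Pi$ with $X_i(-1)$ as its first factor, or as its last. Hence $X_i(1)\Pi=\Pi X_i(1)=0$.

If $i$ is inside an odd block, then $X_i(1)$ commutes with $\Pi$. Moreover $X_i(1)\Psi$ lies in the image of $X_{i'}(1)$, where $i'$ is the mirror image of $i$ in its pair. Therefore $\Pi\Psi\in\cH$.

To see that $\Pi\Psi\ne0$, take the path that climbs from $1$ to $k+1$ and descends again on every pair. It is determined by its heights at the ends of the blocks, and $\Pi$ multiplies it by a product of nonzero factors $[1+m]$.

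Since $\phi=\Xi^+\Xi^-$, relation \eqref{rec} gives $\cT_j=d_j\,\Xi(v+\frac{j+1}2)\Xi(v-\frac{j+1}2)$ on $\Pi\Psi$. Division by $D_j$ leaves $d_jE_j$, by the same cancellation as for $F_j$.
\end{proof}

\section{The Largest Eigenvalue at Finite Width}

\subsection{Integral equations}

We regard all functions as functions of $x$, where $v=ix/\pi$. The strip $|\re v|\le\frac12$ becomes $\St=\{|\im x|\le\pi/2\}$, and for real $x$ the $f^\pm$ are the boundary values of $f$. Put
\[
\omega=\pi r\im\tau=\tfrac r2\log(1/|t|),
\]
with $\omega=\infty$ at $t=0$. On $\R$ we have $E_j>0$, $F_j>0$ and $G_j\ge0$, because $N/2$ is even. Since $I_j\subset[1,\frac r2-1]$, the function $E_j$ has no zeros in $\St$, and $F_j$ has none in its interior. Define
\[
\kappa_j=\exp(K*\log F_j),\qquad S_j=G_j\,\kappa_{j-1}\kappa_{j+1}/F_j .
\]

Let $f\not\equiv0$ be a theta function, or a trigonometric polynomial if $t=0$. Away from the zeros, $\log f$ grows at most quadratically along $\St$. So the Poisson--Jensen formula holds: for real $x$,
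\begin{equation}\label{PJ}
\log|f(x)|=\bigl(K*\log|f^+f^-|\bigr)(x)+\sum_z\log\left|\frac{\sinh\frac{x-z}2}{\cosh\frac{x-\bar z}2}\right|.
\end{equation}
The sum runs over the zeros in the interior of $\St$, and its terms are nonpositive. If $f$ has no zeros in $\St$, every holomorphic branch of its logarithm satisfies
\begin{equation}\label{P}
\log f=K*\bigl((\log f)^++(\log f)^-\bigr)\quad\text{on }\R .
\end{equation}

By \eqref{PJ} for $F_j$ and by \eqref{FG}, we have $\log S_j=\log G_j-K*\log|G_j^+G_j^-|$. So $\log S_j$ is the sum over zeros in \eqref{PJ} for $f=G_j$. In $\St$, the zeros of $\psi(v)$ are $x=m\omega\pm i\pi\eta$, with $m$ arbitrary if $t>0$ and even if $t<0$. The function $\psi(v+\frac r2)$ has zeros there only if $t<0$, namely those with $m$ odd. Consequently
\begin{equation}\label{S}
S_j(x)=\prod_{m\in\Z:\ k_m=j}\left(\frac{\cosh(x-m\omega)-\cos\pi\eta}{\cosh(x-m\omega)+\cos\pi\eta}\right)^{N/2},
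\qquad k_m=\begin{cases}l&(t<0,\ m\text{ odd}),\\ k&\text{otherwise.}\end{cases}
\end{equation}
At $t=0$ only $m=0$ occurs. In particular, $S=(S_j)$ is a source.

\begin{thm}\label{finite}
Let $N\in4\Z_{>0}$, $-1<t<1$ and $0\le\eta\le\frac12$.

{\rm(i)} There is a joint eigenvalue $T^*$ without zeros in $\St$ such that $T^*_j=\kappa_j\,e^{a_j[S]}$ on $\R$.

{\rm(ii)} Every joint eigenvalue satisfies $|T_j(x)|\le T_j^*(x)$ for all $j$ and all real $x$.

{\rm(iii)} $\Lambda_N(t)$ is a positive real analytic function on $(-1,1)$.
\end{thm}

\noindent{\it Remark 4.1.} At $\eta=0$, parts (i) and (ii) give $\Lambda_N=\kappa_k(0)e^{a_k[S](0)}$ with $0\le a_k\le\log d_k$. So the limit $\kappa$ in \eqref{defc} exists, and
\begin{equation}\label{cN}
\log\kappa=2\sum_{b=1}^k\int_\R K(x)\log\bigl|[b+\tfrac{ix}\pi]\bigr|\,dx,\qquad c_N(t)=\frac{6N}\pi\,a_k[S](0).
\end{equation}

\subsection{Proof of Theorem \ref{finite}}

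The proof rests on two lemmas. Put $g_j=T_j/E_j$ and $\rho_j=F_j/(E_j^+E_j^-)$. For $t\ne0$ these are elliptic, by Lemma \ref{sym}. Since $E_{h-j}(v)=E_j(v+\frac r2)$, we have
\begin{equation}\label{shift}
g_j(x+\omega)=g_j(x)\quad(t>0),\qquad g_j(x+\omega)=\cY\,g_{h-j}(x)\quad(t<0).
\end{equation}
The same holds for $\rho_j$ with $\cY$ omitted. It therefore suffices to control these functions on $Q=\{x\in\St:|\re x|\le\omega/2\}$.

\begin{lem}\label{unif}
Let $(\eta_n,t_n)\to(\eta,t)$ in $[0,\frac12]\times(-1,1)$. Then the matrix $g_j$ is bounded on $\St$, and $\sup_{Q_n}\|g_j^{(n)}-g_j\|\to0$. Moreover $\delta\le\rho_j^{(n)}\le1/\delta$ on $\R$, for some $\delta>0$ independent of $n$.
\end{lem}

\begin{proof}
For $t\ne0$ this follows from continuity and compactness. Let $t=0$. On $Q_n$, the function $\log\bigl([v-b]/\sin\frac{\pi(v-b)}r\bigr)$ and its derivatives are $O(|t_n|^{1/2})$, for real $b$. So on $Q_n\cap\R$ the function $\rho_j^{(n)}$ is $1+o(1)$ times the corresponding ratio of sines. That ratio is positive on $\R$ and tends to $1$ at infinity, uniformly in $\eta$. This proves the last claim.

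For nonzero nome we have the partial fraction expansion
\[
g_j=A+\sum_{b\in\pm I_j}\ \sum_{\nu=1}^{N/2}A_{b,\nu}\,\partial_v^\nu\log[v-b].
\]
The matrices $A_{b,\nu}$ are determined by the principal parts, and $A$ by the value at $v=0$. They are therefore continuous in $(\eta,t)$, and the expansion persists at $t=0$. The first two claims follow.
\end{proof}

Call a joint eigenvalue {\it regular} if $\cY=1$ and, for all $j$,
\[
\inf_\St|g_j|>0,\qquad \sup_\R|\arg g_j|<\pi/4 .
\]

\begin{lem}\label{reg}
A regular eigenvalue satisfies $T_j=\kappa_je^{a_j[S]}$ on $\R$. In particular it is unique, and it is positive on $\R$. Moreover $|g_j|^2\ge\inf_\R\rho_j$ on $\St$.
\end{lem}

\begin{proof}
By \eqref{PJ}, $\log(\kappa_j/E_j)=K*\log\rho_j$, which is bounded. Hence $a_j=\log(T_j/\kappa_j)$ defines an element of $\mathcal U$, with $a_0=a_h=0$. Equation \eqref{Tred} reads
\[
T_j^+T_j^-=F_j\bigl(1+S_je^{a_{j-1}+a_{j+1}}\bigr).
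\]
So \eqref{P} gives $a_j=\cA_S(a)_j+\pi in_j$ with $n_j\in\Z$. Both $a$ and $\cA_S(a)$ lie in $\mathcal U$, so $n_j=0$ and $a=a[S]$.

Now $g_j$ is real on $\R$. Thus $|g_j^\pm|^2=g_j^+g_j^-\ge\rho_j$. The last claim follows from the maximum principle for the bounded function $1/g_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $(\eta_n,t_n)\to(\eta,t)$, and let $T^{(n)}$ be joint eigenvalues. Along a subsequence their unit eigenvectors converge, so $T^{(n)}$ converges to a joint eigenvalue $T$. By Lemma \ref{unif}, $\sup_{Q_n}|g_j^{(n)}-g_j|\to0$ along it. The eigenvalue $\pm1$ of $\cY$ is eventually constant. We obtain two facts.
\begin{enumerate}
\item[(a)] If all $T^{(n)}$ are regular, so is $T$. Indeed, positivity and the lower bound of Lemma \ref{reg} pass to the limit.
\item[(b)] If $T$ is regular, so is $T^{(n)}$ for large $n$. This follows from \eqref{shift}.
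\end{enumerate}

Suppose that a regular eigenvalue $T^*$ exists at $(\eta_0,t_0)$. Choose a linear combination $B$ of finitely many matrices $T_j(v)$ which separates the joint eigenvalues at that point. Let $P(\eta,t)$ be the Riesz projector of $B(\eta,t)$ for a small circle around the value of $B$ on $T^*$. Its range is nonzero and invariant under all $T_j(v)$. As $(\eta,t)\to(\eta_0,t_0)$, the joint eigenvalues on this range can accumulate only at $T^*$. By (b), all of them are regular when $(\eta,t)$ is close to $(\eta_0,t_0)$.

For fixed $t$, the set of $\eta$ for which a regular eigenvalue exists is therefore open. It is closed by (a), and it contains $\frac12$ by Proposition \ref{singlet}. With Lemma \ref{reg} this proves (i).

Let $T$ be any joint eigenvalue, and put $b_j=\max(0,\log|T_j/\kappa_j|)$. These functions are bounded on $\R$, and $b_0=b_h=0$. By \eqref{PJ} and \eqref{Tred},
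\[
\log|T_j|\le K*\log\bigl(F_j+G_j|T_{j-1}T_{j+1}|\bigr)\le\log\kappa_j+\cA_S(b)_j .
\]
This also holds trivially if $T_j\equiv0$. Since $\cA_S(b)\ge0$, we get $b\le\cA_S(b)$. Lemma \ref{fix}(ii) proves (ii).

Every eigenvalue of $T_k(0)$ belongs to a joint eigenvalue, so $\Lambda_N=T_k^*(0)$ at $\eta=0$. For real $t$ near $t_0$, the only joint eigenvalue on the range of $P(0,t)$ is the regular one. Hence $\Lambda_N=\operatorname{tr}(P\,T_k(0))/\operatorname{rank}P$, which is analytic in $t$. This proves (iii).
\end{proof}

\section{The Scaling Limit}

In this section $\eta=0$. The factors in \eqref{S} are then $\tanh^N\frac{x-m\omega}2$. We shall use
\begin{equation}\label{tanh}
-\log|\tanh(x/2)|\ge2e^{-|x|},
\end{equation}
and the fact that the ratio of the two sides tends to $1$ as $|x|\to\infty$.

\subsection{The two crossovers}

\begin{thm}\label{main}
Let $1\le k<l$. Put $R_1=4N|t|^{r/4}$ and $R_2=4N|t|^{r/2}$. As $N\to\infty$ in $4\Z$,
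\begin{align}
\sup_{-1<t\le0}\ &\bigl|c_N(t)-C^-_{k,l}(R_1)-C^+_{k,l-k}(R_2)+c_{k,l-k}\bigr|\longrightarrow0,\label{IV}\\
\sup_{0\le t<1}\ &\bigl|c_N(t)-C^+_{k,l}(R_1)\bigr|\longrightarrow0.\label{III}
\end{align}
In particular, in regime IV, $c_N(t)\to C^-_{k,l}(R)$ if $R_1\to R<\infty$, and $c_N(t)\to c_{k,l-k}$ if $|t|^{-r/4}\ll N\ll|t|^{-r/2}$.
\end{thm}

\begin{proof}
The scaling functions are continuous on $[0,\infty]$. So it suffices to treat sequences $(N,t)$ along which $N\to\infty$, $R_1\to R$ and $R_2\to R'$ in $[0,\infty]$.

The source $S$ is even in $x$, and so is the solution. With $x=y+\log2N$, formula \eqref{cN} becomes
\[
c_N=\frac{12N}\pi\int_0^\infty K(x)\log(1+Y_k(x))\,dx
=\frac6{\pi^2}\int_{-\log2N}^\infty\frac{e^{-y}}{1+e^{-2x}}\log(1+Y_k(x))\,dy .
\]
By \eqref{tanh}, $Y_k\le d_{k-1}d_{k+1}\exp(-e^{-y})$ in this range. By dominated convergence and Lemma \ref{fix}(iii), we only have to find the limit of the source at fixed $y$.

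Note that $R_1=4Ne^{-\omega/2}$ and $R_2=4Ne^{-\omega}$. Hence
\[
2Ne^{-x}=e^{-y},\qquad 2Ne^{x-\omega}=\tfrac14R_1^2e^y,\qquad 2Ne^{x-2\omega}=\tfrac14R_2^2e^y .
\]
The factor $m=0$ of \eqref{S} always tends to $\exp(-e^{-y})$.

{\it Case $R<\infty$.} Here $R'=0$ and $\omega-x\to\infty$. The factor $m=1$ tends to $\exp(-R^2e^y/4)$, and the product over $m\ne0,1$ tends to $1$. The factor $m=1$ sits on the node $k$ if $t>0$, and on the node $l$ if $t<0$. So we obtain the sources of Definition \ref{defC}, and $c_N\to C^\pm_{k,l}(R)$.

{\it Case $t<0$, $R=\infty$, $R'<\infty$.} Here $\omega\to\infty$ and $2\omega-x\to\infty$. We have
\[
2Ne^{-|x-\omega|}=\min\bigl(\tfrac14R_1^2e^y,\ e^{\omega-y}\bigr)\to\infty,
\]
so $S_l\to0$. The source $S_k$ consists of the factors with even $m$, and it tends to $\exp(-e^{-y}-R'^2e^y/4)$. In the limit $a_l=0$, and $a_1,\dots,a_{l-1}$ solve the massive system with levels $(k,l-k)$. Hence $c_N\to C^+_{k,l-k}(R')$.

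{\it Remaining cases.} By \eqref{tanh}, $S_k\le e^{-R_2/2}$ on $\R$ if $t<0$, and $S_k\le e^{-R_1/2}$ if $t>0$. So $c_N\to0$ if $t<0$ and $R'=\infty$, or if $t>0$ and $R=\infty$.

By the values in Proposition \ref{mono}, these limits agree with \eqref{IV} and \eqref{III}.
\end{proof}

\begin{cor}
For fixed $t\neq0$ the limit $1/\xi(t)=-\lim_{N\to\infty}N^{-1}\log c_N(t)$ exists. For $k<l$,
\[
\xi(t)\sim\tfrac14\,t^{-r/4}\quad(t\downarrow0),\qquad \xi(t)\sim\tfrac14\,|t|^{-r/2}\quad(t\uparrow0).
\]
\end{cor}

\begin{proof}
We have $S_k\log2\le\log(1+Y_k)\le d_{k-1}d_{k+1}S_k$. Also $S_k=\sigma^N$, where $\sigma(x)=\prod_m|\tanh\frac{x-mD}2|$, with $D=\omega$ for $t>0$ and $D=2\omega$ for $t<0$. So $1/\xi=-\log\max\sigma$. By \eqref{tanh}, $-\log\sigma\ge2e^{-x}+2e^{x-D}\ge4e^{-D/2}$ on $[0,D]$. At $x=D/2$ this bound is asymptotically sharp as $D\to\infty$.
\end{proof}

\noindent{\it Remark 5.1.} For $k=1$ the weights are positive and $c_{1,l}=1-6/(r(r-1))$. The theorem then describes the crossover from the minimal model $M(r-1,r)$ to $M(r-2,r-1)$, for every $r\ge5$. For $r=5$ the three central charges are $\frac7{10}$, $\frac12$ and $0$.

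\subsection{The sign of the coupling}

\begin{thm}\label{sign}
Let $1\le k<l$. There are a function $\cF$, holomorphic near $0$, and constants $B_\pm,B'_\pm$ such that for small $R>0$
\begin{equation}
C^\pm_{k,l}(R)=\cF\bigl(\pm R^{4/r}\bigr)+B_\pm R^2+B'_\pm R^2\log R .
\end{equation}
Here $\cF(0)=c_{k,l}$ and $\cF'(0)=0$. If $r$ is odd, then $B'_\pm=0$.
\end{thm}

The two regimes are joined analytically at finite width, by Theorem \ref{finite}(iii). The following estimate carries this over to the scaling limit.

\begin{lem}\label{cont}
There is a constant $M$, depending only on $k$ and $l$, such that $\omega\mapsto c_N(e^{-2\omega/r})$ extends holomorphically to
\[
\Omega_N=\{\re\omega>2\log2N+2M,\ \ |\im\omega|<2\pi r\}.
\]
The extensions are bounded uniformly in $N$.
\end{lem}

\begin{proof}
All implied constants depend only on $k$ and $l$. Fix a real $\omega_0\ge2\log2N+2M$, and let $S^0$ and $a^0$ be the source and the solution in regime III at $\omega_0$. Put $x_0=(\omega_0-M)/2$, so that $2Ne^{-x_0}\le e^{-M/2}$.

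We bend the line of integration slowly, far from the zeros of the source. Let $\chi$ be the continuous function which vanishes on $[-x_0,x_0]$, is linear on $[x_0,x_0+M]$, and satisfies $\chi(x+\omega_0)=\chi(x)+1$. For $|z|<2\pi r$ put
\[
\gamma(x)=x+z\chi(x),\qquad S^z_k(x)=\prod_{m\in\Z}\tanh^N\frac{\gamma(x-m\omega_0)}2,\qquad S_j^z=1\quad(j\ne k).
\]
Consider the map
\[
\cA^z(a)_j(x)=\int_\R K\bigl(\gamma(x)-\gamma(x')\bigr)\gamma'(x')\,\log\bigl(1+S_j^ze^{a_{j-1}+a_{j+1}}\bigr)(x')\,dx' .
\]

The function $\chi$ has Lipschitz constant $1/M$. So $\gamma(x)-\gamma(x')=(x-x')(1+O(1/M))$, and for large $M$
\[
K\bigl(\gamma(x)-\gamma(x')\bigr)\gamma'(x')=K(x-x')+O\bigl(M^{-1}e^{-|x-x'|/3}\bigr).
\]
Furthermore $\gamma(x)=x$ for $|x|\le x_0$, and
\begin{equation}\label{far}
|\re\gamma(x)|\ge x_0+\tfrac12(|x|-x_0)\qquad(|x|\ge x_0).
\end{equation}
Thus the factor of $S_k^z$ with $|x-m\omega_0|\le x_0$, if there is one, does not depend on $z$. The product of the others is $1+O(Ne^{-x_0})$. Hence $S^z_k=S_k^0\,(1+O(e^{-M/2}))$.

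On the ball $\|a-a^0\|\le\pi/8$ we therefore still have $\re Y_j\ge0$. As in Lemma \ref{fix}, $\cA^z$ has Lipschitz constant $\cos(\pi/h)+O(1/M)$ there, and it moves $a^0$ by $O(1/M)$. For large $M$ it is a contraction of the ball. Its fixed point $a^z$ is a uniform limit of iterates, so it is holomorphic in $z$. By \eqref{tanh} and \eqref{far},
\[
|a^z_k(0)|=O\Bigl(\int_0^{x_0}e^{-x}\exp(-2Ne^{-x})\,dx+e^{-x_0}\Bigr)=O(1/N).
\]

For real $z$, $\gamma$ is a homeomorphism of $\R$ fixing $0$, and $\gamma(x-m\omega_0)=\gamma(x)-m(\omega_0+z)$. So $a^z\circ\gamma^{-1}$ is the solution at $\omega=\omega_0+z$. Thus $\frac{6N}\pi a_k^z(0)$ continues $c_N$ to the disc of radius $2\pi r$ around $\omega_0$. Continuations from overlapping discs agree on a real segment, so they fit together. The discs cover $\Omega_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sign}]
We remove the bulk free energy by comparing two widths. For $q=2,3$ put
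\[
\Delta_{N,q}(t)=c_{qN}(t)-q^2c_N(t)=\frac{6qN}\pi\log\frac{\Lambda_{qN}(t)}{\Lambda_N(t)^q}.
\]
By Theorem \ref{finite}(iii), this function is real analytic on $(-1,1)$. By Lemma \ref{cont}, it continues from $t=e^{-2\omega/r}>0$ to $\omega\in\Omega_{qN}$, with a bound independent of $N$.

For large $\re\omega$ the continuation coincides with the Taylor series at $t=0$. It is therefore invariant under $\omega\to\omega+i\pi r$ throughout $\Omega_{qN}$. So it is a holomorphic function of $t$ in the disc $|t|<(2qNe^M)^{-4/r}$. By real analyticity it equals $\Delta_{N,q}$ also on the negative radius of this disc.

In the variable $\lambda=(4N)^{4/r}t$ the disc does not depend on $N$. By Theorem \ref{main} and Vitali's theorem, $\Delta_{N,q}$ converges to a holomorphic function $\Delta_q(\lambda)$, and
\begin{equation}\label{diff}
C^\pm_{k,l}(qR)-q^2C^\pm_{k,l}(R)=\Delta_q(\pm R^{4/r})\qquad(q=2,3).
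\end{equation}

Write $\Delta_2=\sum_ne_n\lambda^n$, and define
\[
\cF(\lambda)=\sum_{2n\ne r}\frac{e_n\lambda^n}{2^{4n/r}-4},\qquad B'_\pm=\frac{(\pm1)^{r/2}e_{r/2}}{4\log2}\quad(r\text{ even}),
\]
with $B'_\pm=0$ for odd $r$. Fix a sign and put
\[
H(R)=R^{-2}\bigl(C^\pm_{k,l}(R)-\cF(\pm R^{4/r})\bigr)-B'_\pm\log R .
\]
By \eqref{diff} with $q=2$, we have $H(2R)=H(R)$ for small $R$. In particular the continuous function $H$ is bounded.

By \eqref{diff} with $q=3$, the function $R^2(H(3R)-H(R))$ is a power series in $R^{4/r}$. It is multiplied by $4$ when $R$ is doubled, so it is a multiple of $R^2$. Thus $H(3R)-H(R)$ is constant, and the constant is $0$ because $H$ is bounded. As $\log3/\log2$ is irrational, $H$ is a constant $B_\pm$.

Finally $\cF(0)=c_{k,l}$ by Proposition \ref{mono}. Since $C^\pm_{k,l}\le c_{k,l}$ for both signs and $4/r<2$, we get $\cF'(0)=0$.
\end{proof}

\section{Discussion}

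We have determined the Casimir term of the fusion RSOS model for all values of the nome. In regime IV it passes through two coset central charges along Zamolodchikov's massless trajectory, and then follows the massive trajectory of the infrared coset. Theorem \ref{sign} shows that the massless trajectory and the massive one of regime III are the two real directions of a single analytic family.

These results concern the largest eigenvalue only. They do not construct the interpolating field theory, and they leave two problems open.
\begin{enumerate}
\item The convergence of the excited levels, and the resulting map between the spectra of the two cosets. Excited eigenvalues generally have zeros in $\St$. The functions $Y_j$ can then change sign, and Lemma \ref{fix} does not apply.
\item The identification of the Taylor coefficients of $\cF$ with the integrals of conformal perturbation theory.
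\end{enumerate}

It would also be interesting to continue the $U_{q,p}(\widehat{sl_2})$ description of \cite{Konno} to regime IV. Its vertex operators should then show the same crossover in the correlation functions.

\appendix
\section{The Value at $R=0$}

We carry out the usual dilogarithm computation \cite{Z91,KP}. At $R=0$ the source $s_j=\exp(-\delta_{j,k}e^{-y})$ is nondecreasing in $y$. Lemma \ref{fix}, applied to its translates, shows that the smooth functions $a_j$ are nondecreasing, with limits
\[
e^{a_j(\infty)}=d_j^{(h)},\qquad e^{a_j(-\infty)}=\begin{cases}d_j^{(k)}&(j\le k),\\ d^{(l)}_{j-k}&(j\ge k).\end{cases}
\]
At both ends $1+Y_j=e^{2a_j}$.

Put $L_j=\log(1+Y_j)$, with $L_0=L_h=0$. Each $L_j$ is bounded and nondecreasing, and
\[
\log Y_j=-\delta_{j,k}\,e^{-y}+K*(L_{j-1}+L_{j+1}).
\]
Since $K$ is even, Fubini's theorem gives $\int(K*L_i')L_j=\int L_i'\,(K*L_j)$. So the convolution terms cancel in the following sum:
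\[
\sum_{j=1}^{h-1}\int\bigl(L_j\,d\log Y_j-\log Y_j\,dL_j\bigr)=\int e^{-y}(L_k+L_k')\,dy=2\int e^{-y}L_k\,dy .
\]
The $j$-th integrand on the left is $-2\,d\mathcal L\bigl(1/(1+Y_j)\bigr)$, where $\mathcal L$ is the Rogers dilogarithm, with $\mathcal L(1)=\pi^2/6$. Adding a vanishing term for $j=h$, we obtain
\[
C^\pm_{k,l}(0)=\frac6{\pi^2}\sum_{j=1}^h\Bigl(\mathcal L\bigl(e^{-2a_j(-\infty)}\bigr)-\mathcal L\bigl(e^{-2a_j(\infty)}\bigr)\Bigr).
\]
The Kirillov--Reshetikhin identity \cite{Kir} states that
\[
\frac6{\pi^2}\sum_{j=1}^n\mathcal L\bigl((d_j^{(n)})^{-2}\bigr)=\frac{3n}{n+2}\qquad(n\ge1).
\]
Using it for $n=k,l,h$ gives $C^\pm_{k,l}(0)=c_{k,l}$.

\begin{thebibliography}{99}
\bibitem{ABF} G.E. Andrews, R.J. Baxter and P.J. Forrester, J. Stat. Phys. 35 (1984) 193.
\bibitem{BP} R.J. Baxter and P.A. Pearce, J. Phys. A16 (1983) 2239.
\bibitem{BR} V.V. Bazhanov and N.Yu. Reshetikhin, Int. J. Mod. Phys. A4 (1989) 115.
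\bibitem{CSS} \v C. Crnkovi\'c, G.M. Sotkov and M. Stanishkov, Phys. Lett. B226 (1989) 297.
\bibitem{DJKMO} E. Date, M. Jimbo, A. Kuniba, T. Miwa and M. Okado, Nucl. Phys. B290 (1987) 231; Adv. Stud. Pure Math. 16 (1988) 17.
\bibitem{DKKMT} H. Duminil-Copin, K.K. Kozlowski, D. Krachun, I. Manolescu and T. Tikhonovskaia, Commun. Math. Phys. 395 (2022) 1383.
\bibitem{DKLM} H. Duminil-Copin, K.K. Kozlowski, P. Lammers and I. Manolescu, arXiv:2603.06268.
\bibitem{FKS} A. Fring, C. Korff and B.J. Schulz, hep-th/9902011.
\bibitem{HR} L. Hilfiker and I. Runkel, Ann. Henri Poincar\'e 21 (2020) 941.
\bibitem{Huse} D.A. Huse, J. Phys. A16 (1983) 4357; Phys. Rev. B30 (1984) 3908.
\bibitem{Kir} A.N. Kirillov, {\it Dilogarithm identities}, Prog. Theor. Phys. Suppl. 118 (1995) 61.
\bibitem{Kl} A. Kl\"umper, Ann. Physik 1 (1992) 540.
\bibitem{KP} A. Kl\"umper and P.A. Pearce, Physica A183 (1992) 304.
\bibitem{Konno} H. Konno, {\it An elliptic algebra $U_{q,p}(\widehat{sl_2})$ and the fusion RSOS model}, Commun. Math. Phys. 195 (1998) 373.
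\bibitem{Koz} K.K. Kozlowski, Commun. Math. Phys. 357 (2018) 1009.
\bibitem{KNS} A. Kuniba, T. Nakanishi and J. Suzuki, {\it T-systems and Y-systems in integrable systems}, arXiv:1010.1344.
\bibitem{LC} A.W.W. Ludwig and J.L. Cardy, Nucl. Phys. B285 (1987) 687.
\bibitem{PCA} P.A. Pearce, L. Chim and C. Ahn, hep-th/0302093.
\bibitem{PN} P.A. Pearce and B. Nienhuis, {\it Scaling limit of RSOS lattice models and TBA equations}, hep-th/9711185.
\bibitem{RST} F. Ravanini, M. Stanishkov and R. Tateo, hep-th/9411085.
\bibitem{String} {\it The string hypothesis for the XXZ chain}, arXiv:2612.46352.
\bibitem{Z87} A.B. Zamolodchikov, Sov. J. Nucl. Phys. 46 (1987) 1090.
\bibitem{Z91} Al.B. Zamolodchikov, Nucl. Phys. B358 (1991) 497; B358 (1991) 524; B366 (1991) 122.
\end{thebibliography}

\end{document}
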